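\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newcommand{\PP}{\mathbb P}\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}\newcommand{\OO}{\mathcal O}
\newcommand{\rk}{\operatorname{rk}}\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\hk}{hyper-K\"ahler}
\newcommand{\head}[1]{\bigbreak\noindent{\bf #1.}}
\begin{document}

\begin{center}\LARGE\bf The Second Betti Number of\\ Hyper-K\"ahler Manifolds\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\subsection*{Introduction}

The simplest compact irreducible \hk\ manifold is a K3 surface, for which
Noether's formula gives $b_2=22$. Salamon \cite{Sal} extended this fact to real
dimension $4n$, where the Betti numbers and the Euler characteristic satisfy
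\begin{equation}\label{sal}
n\,e(X)=6\sum_{j=0}^{2n-1}(-1)^j(2n-j)^2b_j .
\end{equation}
When $n\ge2$ this equation can be solved for the middle Betti number, and by
itself it puts no limit on $b_2$. We prove a second extension of the K3
formula, in which $b=b_2$ is the only unknown:
\begin{equation}\label{main}
(b+5n-3)^n\;\le\;12^n\,(n+1)!\,\prod_{j=0}^{n-1}\frac{b+2j}{b+j}.
\end{equation}
For $n=1$ it reads $b+2\le24$, and for $n=2$ it reads
$(b+7)^2(b+1)\le864(b+2)$. Equality holds for a K3 surface and for its Hilbert
square. For $n\ge3$ it gives
\[ b_2\le n+20 . \]

Guan \cite{G} deduced from (\ref{sal}) the sharp bound $b_2\le23$ for $n=2$.
Fu, Wang, Wang and Zheng \cite{FWWZ} obtained the same bound for $n=3$.
Conditional bounds for all $n$ were given in \cite{KL,Saw2,BS}. The best
general result known to us is due to Fu, Wang and Zheng \cite{FWZ}. They prove
$b_2\le8n+13$ for $n\ge5$ and $b_2\le46$ for $n=4$, and they announce
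$b_2\le24$ for $n=4$. Their argument and our proof of (\ref{main}) both start
from a Lagrangian fibration over $\PP^n$. Such a fibration exists, after
deformation, by the recent preprints \cite{EM,O1,O2}.

We follow \cite{FWZ} in measuring the ramification of the fibration along a
general line, and we improve both of their estimates for it. The upper estimate
comes from the self-intersection of the zero section, in the associated family
of abelian varieties and in the dual family. The lower estimate comes from the
Mordell--Weil group over the line. We also give a short curvature argument,
which uses no fibration, for a positivity statement expected by Sawon
\cite{Saw2} and by Beckmann and Song \cite{BS}. It gives a quadratic bound on
$b_2$ that is independent of \cite{EM,O1,O2}.

Every known example has $b_2\le24$, and one would like this bound in all
dimensions. We do not prove it for $n\ge5$. Section~3 describes what is missing.

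\subsection*{1. Background and main results}

Throughout, $X$ is a compact irreducible \hk\ manifold of complex dimension
$2n\ge4$, with holomorphic symplectic form $\sigma$, and $b=b_2(X)$. We say that
$X$ is of {\it fibred type} if some deformation of $X$ has a Lagrangian
fibration over $\PP^n$. The SYZ theorem \cite{EM,O1} states that a nonzero nef
isotropic line bundle is semiample. The main theorem of \cite{O2} states that
the base of a projective Lagrangian fibration is $\PP^n$; see also \cite{Liu}.
Together they imply that {\it every $X$ with $b\ge5$ is of fibred type}
\cite[Proposition 2.1]{FWZ}. We use these preprints for nothing else.

\begin{theorem}
If $X$ is of fibred type and $b\ge7$, then (\ref{main}) holds.
\end{theorem}

\begin{corollary}
If $X$ is of fibred type and $n\ge3$, then $b\le n+20$. If $n$ is sufficiently
large, then $b<0.87\,n$. Granted \cite{EM,O1,O2}, both statements hold for
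every $X$.
\end{corollary}

\begin{proof}
The left side of (\ref{main}) increases with $b$ and the right side decreases.
Let $F(n)$ be the right side divided by the left side at $b=n+21$. Then
$F(3)=224/225$, $F(4)<0.988$ and $F(5)=85/87$. Moreover
\[
\frac{F(n+2)}{F(n)}=\frac{4(n+2)(n+3)^{n+1}}{(n+5)^{n+2}}\cdot
\frac{(n+22)(3n+21)(3n+23)(3n+25)}{(2n+21)(2n+22)(2n+23)(2n+24)}.
\]
We have $\big(\frac{n+3}{n+5}\big)^{n+4}<e^{-2}<\frac{13}{96}$ and
$(n+2)(n+5)^2<(n+6)(n+3)^2$. So the first fraction is less than
$\frac{13}{24}\cdot\frac{n+6}{n+3}$. Multiply the numerator of the second
fraction by $n+6$ and its denominator by $n+3$, and expand in descending powers
of $n-4$. The coefficients are
\[\begin{array}{rrrrrr}
27,&1917,&52053,&684903,&4401840,&11111100,\\
16,&1088,&29148,&382888,&2449772,&6041280.
\end{array}\]
Each upper entry is less than $24/13$ times the lower one. Hence $F(n+2)<F(n)$
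for $n\ge4$, and $F(n)<1$ for all $n\ge3$.

For $b=\beta n$, the $n$th root of (\ref{main}), divided by $n$, tends to
\[ 5+\beta\le\frac{12}{e}\exp\int_0^1\log\frac{\beta+2x}{\beta+x}\,dx. \]
At $\beta=0.87$ the right side is less than $5.86$.
\end{proof}

Let $X$ be of fibred type. By Matsushita \cite{M3}, the fibration persists on
the deformations that keep the pull-back of the hyperplane class of type
$(1,1)$. We may therefore assume that $X$ is projective with a fibration
$f\colon X\to B=\PP^n$, and is very general among such deformations preserving
an ample class. The transcendental part $T\subset H^2(X,\Q)$ then has dimension
$b-2$ and Hodge group $SO(T)$.

Let $\Delta\subset B$ be a hypersurface such that $f$ is smooth over
$B^\circ=B\setminus\Delta$, and let $L$ be a general line. For
$p\in L\cap\Delta$ let $g_p$ be the monodromy around $p$ on the first homology
of a smooth fibre. Set
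\[ \kappa=\sum_p\rk(g_p-1),\qquad
\nu=\#\{p: -1\text{ is an eigenvalue of }g_p\}. \]
Theorem~1 is an immediate consequence of the next result.

\begin{theorem}
In this situation, if $b\ge7$ then
\[ b+5n-3\;\le\;\kappa+\nu\;\le\;
12\Big[(n+1)!\prod_{j=0}^{n-1}\frac{b+2j}{b+j}\Big]^{1/n}. \]
\end{theorem}

\noindent The corresponding estimates in \cite{FWZ} are
$b+4n-2\le\kappa\le12n+11$, for $n\ge5$.

For the last result, let $q$ be the Beauville--Bogomolov form. A characteristic
class $\alpha\in H^{4k}(X)$ has a Fujiki constant $C(\alpha)$, defined by
$\int\alpha\,x^{2n-2k}=C(\alpha)q(x)^{n-k}$ for $x\in H^2(X)$. Set
\[ Q=\frac{(2n-3)\,C(c_2^2)\,C(1)}{(2n-1)\,C(c_2)^2}. \]
Beckmann and Song \cite[\S2]{BS} show that
\begin{equation}\label{bs}
Q\ge1-\frac2{b+2n-2},\qquad 24\,C(\mathrm{ch}_4)=5\,C(c_2^2)\,(Q^{-1}-1).
\end{equation}
Thus $b$ is bounded as soon as $Q$ is bounded away from $1$ from above.

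\begin{theorem}
Every $X$, of fibred type or not, satisfies $Q\le1-2/\big((2n+1)(n+3)\big)$.
Consequently $C(\mathrm{ch}_4)>0$ and $b\le2n^2+5n+5$.
\end{theorem}

\subsection*{2. Proofs}

We begin with Theorem~2. We use three results of Matsushita \cite{M1,M2,M3}.
The map $f$ is equidimensional, hence flat. One has $R^if_*\OO_X=\Omega^i_B$.
The restriction of $H^2(X,\Q)$ to a smooth fibre has rank one.

Let $\A\to B^\circ$ be the abelian scheme of translations of the fibres.
Hamiltonian flows identify it with $T^*B^\circ/\Lambda_0$, where $\Lambda_0$ is
the local system of integral first homology groups. Put $V=\Lambda_0\otimes\Q$,
and let $\Gamma$ be its monodromy group. By Zariski's theorem the $g_p$
generate $\Gamma$. By the invariant cycle theorem $V^\Gamma=0$, and the
invariant alternating forms on $V$ are the multiples of one polarization
$\psi$.

For a lattice $\Lambda$ in $V$, or in a nondegenerate subspace of $V$, let
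$c(\Lambda)$ be the absolute value of the Pfaffian of $\psi$ on $\Lambda$. Let
$\Lambda^*$ be the dual lattice with respect to $\psi$, so that
$c(\Lambda^*)=1/c(\Lambda)$. We scale $\psi$ by a positive rational number so
that $\Lambda_0^*\subset\Lambda_0$.

\head{Local monodromy} The first lemma is known; see \cite{HO} for the
structure of the singular fibres.

\begin{lemma}\label{loc}
Each $g_p$ is the identity on a nondegenerate subspace of $V$ of codimension
two.
\end{lemma}

\begin{proof}
By Bertini's theorem $X_L=f^{-1}(L)$ is smooth. So $n-1$ local equations of $L$
give Hamiltonian vector fields that are independent at every point of the fibre
$X_p$. The closure of $\A|_L$ in $\Aut(X_L/L)$ is a flat, hence smooth, group
scheme. Its fibre at $p$ has dimension $n$, and these fields lie in its Lie
algebra. The connected affine part of that fibre fixes a point of $X_p$ by
Borel's theorem, so it has dimension at most one. The abelian part therefore
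has dimension at least $n-1$. The map to the N\'eron model is injective on
torsion, so the same holds for the N\'eron model. The lemma now follows from
Grothendieck's orthogonality theorem \cite[IX.2.4]{SGA}.
\end{proof}

On the orthogonal plane, $g_p$ acts as a quasi-unipotent element of $SL_2(\Z)$.
Given a $\Gamma$-stable lattice $\Lambda$, we define a weight $w_p(\Lambda)$,
equal to $0$ if $g_p=1$, as follows.

(i) Suppose that $g_p\ne1$ is unipotent. Write $g_px=x\pm\mu\,\psi(v,x)v$, with
$\mu>0$ and $v$ primitive in $\Lambda$, and write $\psi(v,\Lambda)=e\Z$ with
$e>0$. Then $\mu e$ is a positive integer. Set $w_p(\Lambda)=\mu e^2$ and
$r_p=1$. We also set $r_p=1$ if $g_p=1$.

(ii) Otherwise $V_0=\ker(g_p-1)$ is nondegenerate of codimension two, and the
eigenvalues on $V_1=V_0^\perp$ have order $r_p\in\{2,3,4,6\}$. Set
\[ w_p(\Lambda)=\frac{12}{r_p}\cdot\frac{c(\Lambda)}{c(\Lambda\cap V_0)}. \]

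\begin{lemma}\label{dual}
$\displaystyle\sum_p\sqrt{w_p(\Lambda)\,w_p(\Lambda^*)}\ge\kappa+\nu$.
\end{lemma}

\begin{proof}
In case (i), passing to $\Lambda^*$ replaces $v,e,\mu$ by $v/e,1/e,\mu e^2$.
The product of the two weights is $(\mu e)^2\ge1$.

In case (ii), let $\mathrm{pr}_i$ be the projection to $V_i$. The lattice
$\Lambda^*\cap V_0$ is dual to $\mathrm{pr}_0\Lambda$. So the product of the
weights is $144/(r_p^2\,m)$, where
\[ m=[\mathrm{pr}_0\Lambda:\Lambda\cap V_0]=[\mathrm{pr}_1\Lambda:\Lambda\cap V_1]. \]
As $(g_p-1)\mathrm{pr}_1\Lambda\subset\Lambda\cap V_1$, we have
$m\le\det(g_p-1|V_1)$. This determinant is $4,3,2,1$ for $r_p=2,3,4,6$. The
product is therefore at least $9,\frac{16}3,\frac92,4$ respectively.
\end{proof}

\head{A model with a section} Fix a $\Gamma$-stable lattice
$\Lambda\subset\Lambda_0$, and put $\A_\Lambda=T^*B^\circ/\Lambda$ and
$c=c(\Lambda)$. We compactify $\A_\Lambda$ by the minimal model program, as in
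Sacc\`a \cite{Sac}, while keeping a neighbourhood of the zero section intact.

A {\it primitive symplectic variety} is here a normal projective variety with
$H^1(\OO)=0$, whose smooth locus has a holomorphic 2-form that is unique up to
scale, is symplectic, and extends to a resolution. Its second cohomology is a
pure Hodge structure with $h^{2,0}=1$, which injects into that of a resolution.
It carries a form $q$ of signature $(3,b_2-3)$ satisfying the Fujiki relation
\cite{BL}.

\begin{lemma}\label{model}
There are a primitive symplectic variety $Y$ with $b_2(Y)\ge b$, a morphism
$\pi\colon Y\to B$, an open subset $P\subset Y$ and a $\pi$-ample
$\Q$-Cartier divisor $M$ with the following properties.

{\rm(a)} $P$ is smooth over $B$ and equals $\A_\Lambda$ over $B^\circ$. Its
fibre over a general point of each component of $\Delta$ is irreducible. The
complement $Y\setminus P$ has codimension at least two.

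{\rm(b)} The zero section extends to a section $Z\subset P$, with normal bundle
$\Omega^1_B$.

{\rm(c)} $M$ is trivial on $Z$. On the fibres of $\A_\Lambda$ it is symmetric,
with class $\psi$.
\end{lemma}

\begin{proof}
Hamiltonian flows define a holomorphic map $\exp\colon T^*B\to\Aut(X/B)$. We
claim that it is an immersion along the zero section. Given $p\in B$, cut $X$
by $n$ general very ample divisors to get a smooth $B'$ that is finite over a
neighbourhood of $p$. Let $\alpha$ be a local 1-form whose Hamiltonian field
vanishes on the scheme $X_p$. Then $f^*\alpha\in\mathfrak m_p\Omega^1_X$.
Restricting to $B'$ and taking the trace gives
$\alpha\in\mathfrak m_p\Omega^1_B$, which proves the claim. So $\exp$ is
injective on a disc bundle $U$ around the zero section.

The closure of $\A$ in $\Aut(X/B)$ is quasi-projective. Let $\bar P$ be its
normalization in the function field of $\A_\Lambda$. The map $\exp$ lifts to an
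injective holomorphic map $U\to\bar P$. This is an open embedding, because
$\bar P$ is normal of dimension $2n$. Let $Z$ be the image of the zero section.
The canonical symplectic form on $T^*B$ induces a form $\sigma'$ on
$\A_\Lambda\cup U$.

Consider the rational map $X\dashrightarrow\A$ sending $x$ to $\sum(x-y)$, where
$y$ runs over the points of $B'$ in the fibre of $x$. It pulls the canonical
form back to $\pm\big(\deg(B'/B)\,\sigma-f^*\mathrm{tr}(\sigma|_{B'})\big)$.
The trace vanishes, since $B$ has no holomorphic 2-forms. Composing with an
isogeny gives a dominant map $X\dashrightarrow\A_\Lambda$ under which $\sigma'$
pulls back to a nonzero multiple of $\sigma$. Hence $\sigma'$ is algebraic, and
is holomorphic on every smooth compactification. Such a compactification has
$h^{1,0}=0$ and $h^{2,0}=1$, and its transcendental part is isomorphic to $T$.

Take the locus in $\bar P$ where the map to $B$ is smooth and $\sigma'$ is
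nondegenerate. Remove from it the prime divisors over $\Delta$ that miss $U$,
and call the result $P$. Exactly one prime divisor of $P$ lies over each
component of $\Delta$, and it contains a section. Its general fibre is
therefore irreducible. Inversion extends to $\bar P$. Add an ample divisor to
its image under inversion, twist by a multiple of the hyperplane class $\eta$
of $B$, and rescale. This gives a relatively ample $M$ on $P$ satisfying (c).

Let $\tilde Y\to B$ be a smooth projective compactification of $P$. The
canonical divisor $E=\mathrm{div}(\sigma'^n)$ is effective and misses $P$. It
is vertical, and omits a divisor over each prime divisor of $B$. For such a
``very exceptional'' $E$, a minimal model program over $B$ terminates and
contracts $E$ \cite[Theorem 1.8]{Bi}. Its steps take place inside $E$. We
obtain a $\Q$-factorial terminal primitive symplectic variety $Y_1\supset P$.

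Let $D_1,\dots,D_k$ be the prime divisors in $Y_1\setminus P$. They are
vertical, so $q(D_j,\eta)=0$ by the Fujiki relation. On
$\eta^\perp\cap H^{1,1}$ the form $q$ is negative semidefinite, with kernel
spanned by $\eta$. Suppose that a combination of the $D_j$ has class
proportional to $\eta$. It misses $Z$, so its class is zero, and a multiple of
it is the divisor of a function. This function comes from $B$ and has no zeros
on $Z$, so it is constant. Thus $q$ is negative definite on the $D_j$, and we
can extend $M$ to $Y_1$ so that $q(M,D_j)=0$ for all $j$.

Every section of $NM+s\eta$ on $P$ now extends to $Y_1$. Indeed, write its
divisor as $F+D^+-D^-$. Here all three are effective, $F$ contains no $D_j$,
and $D^\pm$ are combinations of the $D_j$ with no common component. Distinct
prime divisors pair non-negatively under $q$, so
$q(D^-)=q(F+D^+,D^-)\ge0$. Hence $D^-=0$.

It follows that the algebra $\bigoplus_N\pi_*\OO_P(NM)$ is the relative section
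algebra of $M$ on $Y_1$, which is finitely generated \cite{BCHM}. Let $Y$ be its
Proj. It contains $P$, because $M$ is relatively ample on $P$. A divisor in
$Y\setminus P$ would give sections on $P$ with poles along it, so there is
none. Hence $Y$ is primitive symplectic. Finally, $H^2(Y,\Q)$ contains $T$, $M$
and $\eta$, so $b_2(Y)\ge b$.
\end{proof}

Normalize $q$ on $Y$ by $q(M,\eta)=1$, and write $q(M)=2\rho$. Since
$q(\eta)=0$ and $\int M^n\eta^n=n!\,c$, the Fujiki relation gives
\begin{equation}\label{fuj}
\int_Y\alpha^{2n}=\frac{(2n)!}{2^nn!}\,c\,q(\alpha)^n,\qquad
\int_YM^{n+1}\eta^{n-1}=(n+1)!\,c\,\rho .
\end{equation}

\head{The self-intersection of the section} We project $[Z]$ to the subalgebra
generated by $H^2$. Guan \cite{G} did this for $c_2$, and Hassett and Tschinkel
\cite{HT} for a Lagrangian plane.

\begin{lemma}\label{hr}
If $\rho>0$, then
$\displaystyle(2\rho)^n\le c\,(n+1)!\prod_{j=0}^{n-1}\frac{b+2j}{b+j}$.
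\end{lemma}

\begin{proof}
Put $\beta=b_2(Y)\ge7$. The monodromy group of locally trivial deformations of
$Y$ has finite index in the orthogonal group of $H^2(Y,\Z)$
\cite[Theorem 1.1]{BL}. So its Zariski closure contains $SO(q)$. These
deformations are topologically trivial \cite{AV}, so monodromy also acts on the
intersection cohomology $IH^*(Y)$. We draw two conclusions.

First, $\eta^{n+1}=0$ implies that $\alpha^{n+1}=0$ whenever $q(\alpha)=0$. The
quotient of $\mathrm{Sym}^*H^2$ by these relations satisfies Poincar\'e duality
with top degree $2n$ \cite{Bo}. It therefore injects into $IH^*(Y)$, as a
subspace $S$ on which the intersection pairing is nondegenerate.

Second, the determinant of $\omega^2\colon IH^{2n-2}\to IH^{2n+2}$ is an
$SO(q)$-invariant polynomial in $\omega\in H^2$, so it is a multiple of a power
of $q(\omega)$. It is nonzero by the hard Lefschetz theorem. Let $\omega$ vary
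in the positive cone of $H^{1,1}(Y,\mathbb R)$, which is connected. The
intersection form on the real $(n,n)$-classes in $IH^{2n}$ killed by $\omega$
then stays nondegenerate. For ample $\omega$ it is definite of sign $(-1)^n$,
by the Hodge--Riemann relations \cite{Sai}. So the same is true for $\omega=M$.

Since $Z$ lies in the smooth locus, it has a class in $IH^{2n}(Y)$, and
$[Z]^2=c_n(\Omega^1_B)=(-1)^n(n+1)$. Let $z$ be its orthogonal projection to
$S$. We have $M[Z]=0$ because $M$ is trivial on $Z$. The class $Mz\in S$ is
then orthogonal to $S$, so $Mz=0$. Applying the previous paragraph to $[Z]-z$,
we find
\begin{equation}\label{zz}
(-1)^nz^2\le n+1 .
\end{equation}

Define $h\in H^{1,1}$ by requiring that $q(h,\alpha)$ be the degree of $\alpha$
on a line in $Z$. Then $\int z\,\alpha^n=q(h,\alpha)^n$. Use $q$ to identify
$\mathrm{Sym}^nH^2$ with the forms of degree $n$ in $\beta$ variables, so that
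pairing with $z$ is evaluation at $h$. By (\ref{fuj}), the intersection pairing
is $c$ times the $L^2$ product for the standard Gaussian measure, on a real
form where $q$ is positive. Hence $z^2=K(h,h)/c$, where $K$ is the reproducing
kernel of that product. The function $K(x,x)$ is a multiple of $q(x)^n$, and
its mean is the dimension $\prod_{j<n}(\beta+j)/n!$. The mean of $q(x)^n$ is
$\prod_{j<n}(\beta+2j)$. Therefore
\[ z^2=\frac{q(h)^n}{c\,n!}\prod_{j=0}^{n-1}\frac{\beta+j}{\beta+2j}. \]
Since $q(h,\eta)=1$ and $q(h,M)=0$, we have $h=M-2\rho\eta+h'$ with $h'$
orthogonal to $M$ and $\eta$. So $q(h)=-2\rho+q(h')\le-2\rho$. The lemma follows
from (\ref{zz}) and $\beta\ge b$.
\end{proof}

\head{The degree along a line} The next lemma is an analogue of Sawon's formula
for the degree of the discriminant \cite{Saw1}. The theta function computation
is a form of the key formula of Moret-Bailly \cite{MB}.

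\begin{lemma}\label{deg}
$24\rho\ge\sum_pw_p(\Lambda)$.
\end{lemma}

\begin{proof}
Let $N$ be large and divisible, and put $R=N^nc$. Let $\mathcal E$ be the direct
image on $L$ of the line bundle $NM$ on the normal variety $\pi^{-1}(L)$. It
has rank $R$, and Riemann--Roch together with (\ref{fuj}) gives
\begin{equation}\label{degE}
\deg\mathcal E=NR\rho+O(R).
\end{equation}
By Lemma~\ref{model}(a), $\mathcal E$ is also the direct image from $P_L=P|_L$.

Choose a cyclic cover $C\to L$ with ramification index $r_p$ over each $p$,
allowing one further branch point. Over $C$ the family $\A_\Lambda$ extends to
a semi-abelian scheme $G$. Trivialize $NM$ along $Z$, and extend it to $G$ so
that the trivialization extends. Let $\mathcal F$ be its direct image on $C$.
The N\'eron mapping property gives a morphism $P_L\times_LC\to G$. It respects
the line bundles, because the fibres are irreducible. Hence $\mathcal F$ is a
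subsheaf of the pull-back $\mathcal E_C$.

We first estimate $\deg\mathcal F$. Near a point of $C$ with coordinate $t$,
the monodromy is $x\mapsto x\pm\mu\psi(v,x)v$ with $\mu\ge0$ and $v$ primitive.
Write $\psi(v,\Lambda)=e\Z$. Choose a primitive Lagrangian sublattice
$\Lambda'\ni v$. Then $G$ is locally a quotient of
$(\Lambda'\otimes\C^*)\times\{|t|<\epsilon\}$, with period matrix
\[ \tau=\frac{\mu\log t}{2\pi i}\,v\otimes v+\tau_0(t), \]
where $\tau_0$ is holomorphic at $0$. For $t\ne0$, a basis of sections of $NM$
is given by the theta functions
\[ \vartheta_a=\sum_{\chi\in a}e^{\pi i\,\tau(\chi,\chi)/N}\chi,\qquad
a\in\mathrm{Hom}(\Lambda',\Z)/N\psi(\Lambda,\cdot). \]
Here $\chi$ is regarded as a character of $\Lambda'\otimes\C^*$.

Give $NM$ the metric with translation-invariant curvature, normalized along the
zero section, and give the fibres volume one. The $\vartheta_a$ are then
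orthogonal, with squared norm a constant times
$(\det\mathrm{Im}\,\tau)^{-1/2}$. Let $\lambda$ be the determinant of the Hodge
bundle of $G$. It has a local generator with squared norm a constant times
$\det\mathrm{Im}\,\tau$. So the induced metric on
$(\det\mathcal F)^2\otimes\lambda^R$ is flat away from the degenerate fibres.

Put $m_a=\min_{\chi\in a}\mu\chi(v)^2/2N$. The functions $t^{-m_a}\vartheta_a$
are single-valued and holomorphic at $t=0$, so they are local sections of
$\mathcal F$. It follows that $\deg\mathcal F+\frac R2\deg\lambda$ is at least
the sum of $\sum_am_a$ over the points of $C$. As $a$ varies, $\chi(v)$ is
equidistributed modulo $Ne$, so $\sum_am_a\ge NR\,\mu e^2/24$. Therefore
\begin{equation}\label{degF}
\frac{\deg\mathcal F}{\deg(C/L)}\ge\frac{NR}{24}\sum_{r_p=1}w_p(\Lambda)-O(R).
\end{equation}

Now take a point of $C$ over some $p$ with $r_p>1$. The inertia group acts on
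the special fibre of $G$. Let $A'$ be the identity component of its fixed
locus. This is an abelian variety of dimension $n-1$ with homology
$\Lambda\cap V_0$, so $h^0(A',NM)=N^{n-1}c'$ where $c'=c(\Lambda\cap V_0)$. Its
conormal bundle in $G$ is an extension of $\OO$ by $\OO$.

Let $I$ be the ideal of $A'$, and put $k=Nc/c'$. The sections of $\mathcal F$
that lie in $I^k$ form a subsheaf of colength at most
\[ \sum_{j<k}(j+1)N^{n-1}c'=\tfrac12(k+1)R. \]
Inertia acts trivially on the special fibre of $P_L\times_LC$, which therefore
maps into $A'$. So these sections are divisible by $t^k$ in $\mathcal E_C$.
Dividing them by $t^k$ gives a subsheaf of $\mathcal E_C$ whose degree exceeds
that of $\mathcal F$ by at least $\frac12(k-1)R$.

There are $\deg(C/L)/r_p$ points over $p$, and $k/2r_p=Nw_p(\Lambda)/24$. Adding
these contributions to (\ref{degF}) and comparing with (\ref{degE}) proves the
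lemma.
\end{proof}

Lemmas \ref{hr} and \ref{deg} give
\[ \sum_pw_p(\Lambda)\le12\Big[c(\Lambda)\,(n+1)!\prod_{j=0}^{n-1}
\frac{b+2j}{b+j}\Big]^{1/n}. \]
Multiply the inequalities for $\Lambda_0$ and $\Lambda_0^*$. The Pfaffians
cancel. The Cauchy--Schwarz inequality and Lemma~\ref{dual} then give the upper
bound in Theorem~2.

\head{Sections over a line} Let $j$ be the inclusion of
$L^\circ=L\setminus\Delta$ in $L$, and identify $V$ with its dual by $\psi$. As
$V^\Gamma=0$, a count of Euler characteristics shows that $H_L=H^1(L,j_*V)$ has
dimension $\kappa-4n$. It is a Hodge structure of weight two, and a summand of
$H^2(X_L,\Q)$ \cite{Z}. The form $\sigma$ is nonzero on $X_L$ and zero on the
fibres, so $T$ embeds in $H_L$. So far this is the argument of \cite{FWZ}.

We have $\Omega^1_B|_L=\OO(-2)\oplus\OO(-1)^{n-1}$, whence
\[ h^2(\OO_{X_L})=h^1(\Omega^1_B|_L)+h^0(\Omega^2_B|_L)=1. \]
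The complement of $T$ in $H_L$ therefore has type $(1,1)$. By Lefschetz's
theorem it is spanned by the classes of sections of $\A|_L$. Thus
\begin{equation}\label{st}
\kappa=b+4n-2+s,
\end{equation}
where $s$ is the Mordell--Weil rank of $\A|_L$. The next two lemmas show that
$s+\nu\ge n-1$, which completes the proof of Theorem~2. For statements close to
the first of them, see \cite{KLM,FWZ}.

\begin{lemma}\label{simple}
The period map of $f$ is generically immersive. Either $\nu\ge2n-2$, or a very
general fibre of $\A$ is simple.
\end{lemma}

\begin{proof}
By Bakker's theorem \cite{Ba}, the period map is generically immersive or
constant. Suppose that it is constant. Then $\Gamma$ is a finite group of
automorphisms of a fibre $A$. The images of the nonzero $g_p-1$ are elliptic
curves, and they generate $A$. Also $T\subset H^1(C')\otimes H^1(A)$ for some
finite cover $C'$ of $L$. So there is a nonzero morphism
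$T\otimes H^1(E)\to H^1(C')(-1)$ for some elliptic curve $E$. As $\dim T\ge5$,
the Hodge group of $T\oplus H^1(E)$ is the product of the two Hodge groups.
Hence $T\otimes H^1(E)$ is irreducible. It has a $(3,0)$ part, which is a
contradiction.

Let $\mathcal D$ be the rational endomorphism algebra of a very general fibre
$\A_o$, with Rosati involution $\dagger$. Identify $H^{1,0}(\A_o)$ with $T_oB$.
The derivative of the period map is then a symmetric cubic form $\gamma$
\cite{DM}. For $\phi\in\mathcal D$ it satisfies
$\gamma(x,\phi y,z)=\gamma(x,y,\phi^\dagger z)$. By symmetry,
\[ \gamma(\phi x,y,z)=\gamma(x,\phi^\dagger y,z)=\gamma(x,y,\phi z)
=\gamma(\phi^\dagger x,y,z). \]
The period map is immersive at $o$, so $\phi=\phi^\dagger$. Hence $\mathcal D$
is a product of totally real fields.

Invariant elements of $\mathcal D$ give invariant alternating forms, so
$\mathcal D^\Gamma=\Q$. It follows that $\Gamma$ permutes transitively the
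eigenspaces of $\mathcal D$ in $V\otimes\mathbb R$, which have even dimension.
If there is only one, then $\mathcal D=\Q$ and $\A_o$ is simple. Otherwise some
$g_p$ moves an eigenspace. Since $\rk(g_p-1)\le2$, the eigenspaces are $n$
planes. For the same reason, every $g_p$ that moves them acts as a
transposition, and so has eigenvalue $-1$. A transitive set of transpositions
of $n$ letters with product $1$ has at least $2n-2$ members, by the
Riemann--Hurwitz formula.
\end{proof}

The last step of the following proof is in the spirit of Voisin's bound for
rational equivalence orbits on abelian varieties \cite{Vo}.

\begin{lemma}
If a very general fibre of $\A$ is simple, then $s\ge n-1$.
\end{lemma}

\begin{proof}
Fix a very general point $o\in B$ and put $A=\A_o$. Let $\Pi\cong\PP^{n-1}$ be
the space of lines through $o$. Let $\Xi$ be the Mordell--Weil group over the
geometric generic line through $o$. It is finitely generated of rank $s$, so it
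is defined over a finite Galois extension of $\C(\Pi)$, with group $W$. Let
$\tilde\Pi$ be the normalization of $\Pi$ in this field. Evaluation at $o$
gives rational maps $u_\xi\colon\tilde\Pi\dashrightarrow A$, which are additive
and $W$-equivariant in $\xi\in\Xi$.

\smallskip{\it Some $u_\xi$ is non-constant.} First note that $V$ has no nonzero
flat section along any line through $o$. Such sections would form a constant
Hodge substructure. As $A$ is simple, the period map would then be constant on
the line, contrary to Lemma~\ref{simple}.

Suppose that all the $u_\xi$ are constant. Let $L$ vary in a small Zariski open
set $\Pi^\circ\subset\Pi$. The relative group $H^1(L,o;j_*V)$ is an extension
of $H_L$ by the constant space $V_o$. Classes in $T$ have flat lifts to it,
since they come from $H^1(B^\circ,V)$. A section $\xi$, together with a
logarithm of its value at $o$, determines a lift of its class. This lift is
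flat on a finite cover of $\Pi^\circ$, because $u_\xi$ is constant. So the
relative group has finite monodromy, and so does its dual
$H^1(L\setminus o,j_*V)$. By averaging, the dual contains an invariant class
with nonzero residue at $o$.

Let $O\subset B^\circ$ be the union of the curves $L^\circ\setminus o$ for
$L\in\Pi^\circ$. Since $H^0(L^\circ\setminus o,V)=0$, the Leray sequence
extends our class to $H^1(O,V)$. The divisors in $B^\circ\setminus O$ are cones
with vertex $o$. The residue along such a cone is a flat section of $V$ along
its general ruling, so it vanishes. By purity the class extends to all of
$B^\circ$. Its residue at $o$ is then zero, a contradiction.

\smallskip{\it Every $u_\xi$ is a morphism.} As the line varies, the sections
$\xi$ define a rational map from a $\PP^1$-bundle to the variety $\tilde Y$ in
the proof of Lemma~\ref{model}, taken for $\Lambda_0$. The pull-back of
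$\sigma'$ is holomorphic, so it vanishes on contraction with the $\PP^1$
direction. Let $\theta\in T_oB=H^0(A,\Omega^1)$ be tangent to the line. At the
point over $o$, this vanishing says that the 1-form $\theta$ kills the image of
$du_\xi$.

In other words, the tautological twisted 1-form on $\Pi\times A$ vanishes on the
closure $\mathcal G$ of the image of $\tilde\Pi$. Passing to a resolution of
$\mathcal G$, we see that it vanishes on every curve in $\mathcal G$. A curve in
$\mathcal G\cap(\{[\theta]\}\times A)$ would be annihilated by $\theta$, and
would generate a proper abelian subvariety of $A$. So $\mathcal G\to\Pi$ is
finite. By Zariski's main theorem $u_\xi$ is regular.

\smallskip{\it Conclusion.} Choose $x\in H^{1,0}(A)$ with $u_\xi^*x\neq0$ for
some $\xi$. The map $\xi\mapsto u_\xi^*x$ extends linearly to
$\Xi\otimes\mathbb R$. Let $x_1,\dots,x_s\in H^1(\tilde\Pi,\C)$ be the images of
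a basis that is orthonormal for a $W$-invariant inner product. The class
\[ \omega=i\sum_{k=1}^sx_k\,\bar x_k \]
is $W$-invariant, so it comes from $H^2(\Pi)$. It has positive degree on the
preimage of a general line in $\Pi$. It is therefore a nonzero multiple of the
hyperplane class, and $\omega^{n-1}\ne0$. On the other hand $\omega^{s+1}=0$,
because the $x_k$ have odd degree. Hence $s\ge n-1$.
\end{proof}

\head{Proof of Theorem 3} Fix a \hk\ metric. We use the tensor calculus of
Rozansky--Witten theory, in the form given by Kapranov \cite{K}. The curvature
is a $\bar\partial$-closed $(0,1)$-form $R_{abc}$ with values in
$\mathrm{Sym}^3T^*X$. Work in a unitary Darboux frame, write $\epsilon$ for the
matrix of $\sigma$, and sum over repeated indices. Set
\[ H_{abcd}=\epsilon^{ef}R_{abe}\wedge R_{cdf},\qquad
K_{ac}=\epsilon^{bd}H_{abcd}. \]
Then $H$ is symmetric in $ab$, in $cd$, and under exchange of the two pairs. The
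tensor $K$ is skew, and represents a nonzero multiple of
$c_2\in H^2(X,\Omega^2)$.

For two tensors of the same even order, let $(S,S')$ be their contraction by
$\epsilon$, index by index. For tensor-valued $(0,2)$-forms put
$\langle S,S'\rangle=\int(S,S')\,\sigma^n\bar\sigma^{n-2}$. This depends only on
the Dolbeault classes. Exchanging the two middle factors $R$ in $(H,H)$ gives
\begin{equation}\label{cross}
\langle H,H\rangle=-\langle K,K\rangle .
\end{equation}

Replace $H$ and $K$ by their harmonic representatives. Write $K=K_0+K_1$, where
$K_0$ is trace-free and $K_1$ is a constant multiple of
$\sigma\otimes\bar\sigma$. For a skew tensor $S$ put
\[ \iota(S)_{abcd}=S_{ac}\epsilon_{bd}+S_{ad}\epsilon_{bc}
+S_{bc}\epsilon_{ad}+S_{bd}\epsilon_{ac}. \]
Then $(H,\iota S)=4(K,S)$. The contraction of $\iota S$ with $\epsilon^{bd}$ is
$(2n+2)S$ if $S$ is trace-free, and $(4n+2)S$ if $S=\epsilon$. Hence
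\[ H=H_0+\frac{\iota K_0}{2n+2}+\frac{\iota K_1}{4n+2}, \]
with $H_0$ totally trace-free. Equation (\ref{cross}) becomes
\begin{equation}\label{sum}
\langle H_0,H_0\rangle+\frac{n+3}{n+1}\langle K_0,K_0\rangle
+\frac{2n+3}{2n+1}\langle K_1,K_1\rangle=0 .
\end{equation}

The quaternionic structure defines a real structure on tensors of even total
order. The tensors $R$, $\sigma$ and $\bar\sigma$ are real, and $(\ ,\ )$ is
positive on real tensors. This real structure commutes with the Dolbeault
Laplacian, and so does contraction with $\bar\sigma$ \cite{V}. So $H_0$ and
$K_1$ are real, and the contraction of $H_0$ with $\bar\sigma$ is a holomorphic
trace-free tensor. That tensor is parallel by Bochner's principle. It vanishes,
because the holonomy group is all of $Sp(n)$.

For a 2-form $S=S_0+S_1$, split into its trace-free and trace parts, one has
\begin{equation}\label{wedge}
2n(n-1)\,S^2\sigma^{n-2}=\big[(n-1)(S_1,S_1)-(S_0,S_0)\big]\sigma^n .
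\end{equation}
The conjugate identity shows that $\langle H_0,H_0\rangle\le0$. Also
$\langle K_1,K_1\rangle>0$, since $C(c_2)\neq0$. By (\ref{sum}),
\[ y:=-\frac{\langle K_0,K_0\rangle}{\langle K_1,K_1\rangle}
\le\frac{(n+1)(2n+3)}{(n+3)(2n+1)}=1-\frac{2n}{(2n+1)(n+3)}. \]
Finally, (\ref{wedge}) gives
\[ 1+\frac y{n-1}=
\frac{\int c_2^2(\sigma\bar\sigma)^{n-2}\int(\sigma\bar\sigma)^n}
{\big(\int c_2(\sigma\bar\sigma)^{n-1}\big)^2}=\frac n{n-1}\,Q. \]
The second equality holds because
$\binom{2k}k\int\alpha(\sigma\bar\sigma)^k=C(\alpha)q(\sigma+\bar\sigma)^k$ for
$\alpha$ of degree $4n-4k$. Thus $Q=1-(1-y)/n$, which gives the stated bound.
The other assertions follow from (\ref{bs}).\qed

\subsection*{3. Examples and remarks}

\noindent{\bf Equality.} For the family of compactified Jacobians of curves of
genus $n$ on a general K3 surface, $b=23$ and $\kappa=6n+18$ \cite{Saw1}. So
$s=2n-3$ by (\ref{st}). The upper bound in Theorem~2 is attained for $n=2$ and
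$n=3$, where it equals $30$ and $36$. The lower bound is attained for $n=2$.
The estimate $\kappa\le30$ for fourfolds with $b=23$ also appears in
\cite{FWZ2}.

For the intermediate Jacobian fibration of a general cubic fourfold \cite{LSV},
$n=5$ and $b=24$. The discriminant is the dual hypersurface, so $\kappa=48$ and
$s=6$. The upper bound is again attained, since
\[ 12^5\cdot6!\cdot\frac{26\cdot28\cdot30\cdot32}{25\cdot26\cdot27\cdot28}=48^5 . \]

The Hilbert square of a K3 surface has $C(1)=3$, $C(c_2)=30$ and
$C(c_2^2)=828$. So $Q=23/25$, and Theorem~3 is sharp for $n=2$. In particular it
proves Guan's bound $b\le23$ without using (\ref{sal}).

\head{The role of the dual fibration} Sawon's formula \cite{Saw1} expresses a
weighted degree of the discriminant through $\int_X\mathrm{td}^{1/2}$, and Jiang
\cite{J} proved that this number is less than $1$. That gives an estimate of the
same kind as Lemmas \ref{hr} and \ref{deg}, for a single lattice. It does not
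bound $\kappa$, because individual weights can be small when the polarization
is not principal. The advantage of the zero section is that it is available for
every lattice, in particular for a dual pair.

\head{What remains} The bound $n+20$ is optimal for $n=3$. For $n=4$ and $n=5$
it gives $24$ and $25$, one more than in the known examples. By Theorem~2 and
(\ref{st}), these two values can occur only if $s=n-1$. Excluding that case
would give the optimal bounds $23$ and $24$. A bound independent of $n$ would
follow from (\ref{st}) if one knew that $\kappa\le6n+O(1)$ and $s\ge2n-O(1)$,
as happens for curves on a general K3 surface. We have not proved either
estimate.

\begin{thebibliography}{99}\footnotesize
\bibitem{AV} E. Amerik, M. Verbitsky, Contraction centers in families of hyperk\"ahler manifolds, Selecta Math. 27 (2021), no. 60.
\bibitem{Ba} B. Bakker, A short proof of a conjecture of Matsushita, Adv. Math. 482 (2025), 110554.
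\bibitem{BL} B. Bakker, C. Lehn, The global moduli theory of symplectic varieties, J. reine angew. Math. 790 (2022).
\bibitem{BS} T. Beckmann, J. Song, Second Chern class and Fujiki constants of hyperk\"ahler manifolds, arXiv:2201.07767.
\bibitem{Bi} C. Birkar, Existence of log canonical flips and a special LMMP, Publ. Math. IH\'ES 115 (2012).
\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. 23 (2010).
\bibitem{Bo} F. Bogomolov, On the cohomology ring of a simple hyperk\"ahler manifold (on the results of Verbitsky), Geom. Funct. Anal. 6 (1996).
\bibitem{DM} R. Donagi, E. Markman, Cubics, integrable systems, and Calabi--Yau threefolds, Israel Math. Conf. Proc. 9 (1996).
\bibitem{EM} P. Engel, M. Mauri, Hyperk\"ahler SYZ conjecture, arXiv:2610.12277.
\bibitem{FWWZ} J. Fu, B. Wang, S. Wang, Z. Zheng, A sharp bound for the second Betti number of hyperk\"ahler sixfolds, arXiv:2610.15803.
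\bibitem{FWZ} J. Fu, S. Wang, Z. Zheng, A linear bound for the second Betti number of hyperk\"ahler manifolds, arXiv:2611.39840.
\bibitem{FWZ2} J. Fu, S. Wang, Z. Zheng, Hyperk\"ahler fourfolds with $b_2=23$ are of $K3^{[2]}$ type, arXiv:2612.04197.
\bibitem{SGA} A. Grothendieck, Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7 I), Lecture Notes in Math. 288.
\bibitem{G} D. Guan, On the Betti numbers of irreducible compact hyperk\"ahler manifolds of complex dimension four, Math. Res. Lett. 8 (2001).
\bibitem{HT} B. Hassett, Y. Tschinkel, Moving and ample cones of holomorphic symplectic fourfolds, Geom. Funct. Anal. 19 (2009).
\bibitem{HO} J.-M. Hwang, K. Oguiso, Characteristic foliation on the discriminant hypersurface of a holomorphic Lagrangian fibration, Amer. J. Math. 131 (2009).
\bibitem{J} C. Jiang, Positivity of Riemann--Roch polynomials and Todd classes of hyperk\"ahler manifolds, J. Algebraic Geom. 32 (2023).
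\bibitem{K} M. Kapranov, Rozansky--Witten invariants via Atiyah classes, Compositio Math. 115 (1999).
\bibitem{KL} Y.-J. Kim, R. Laza, A conjectural bound on the second Betti number for hyper-K\"ahler manifolds, Bull. Soc. Math. France 148 (2020).
\bibitem{KLM} Y.-J. Kim, R. Laza, O. Martin, Isotrivial Lagrangian fibrations of compact hyper-K\"ahler manifolds (2026).
\bibitem{LSV} R. Laza, G. Sacc\`a, C. Voisin, A hyper-K\"ahler compactification of the intermediate Jacobian fibration associated with a cubic 4-fold, Acta Math. 218 (2017).
\bibitem{Liu} Z. Liu, Smoothness criterion for Fano orbifolds and bases of Lagrangian fibrations, arXiv:2610.20496.
\bibitem{M1} D. Matsushita, Equidimensionality of Lagrangian fibrations on holomorphic symplectic manifolds, Math. Res. Lett. 7 (2000).
\bibitem{M2} D. Matsushita, Higher direct images of dualizing sheaves of Lagrangian fibrations, Amer. J. Math. 127 (2005).
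\bibitem{M3} D. Matsushita, On deformations of Lagrangian fibrations, in: K3 surfaces and their moduli, Progr. Math. 315 (2016).
\bibitem{MB} L. Moret-Bailly, Pinceaux de vari\'et\'es ab\'eliennes, Ast\'erisque 129 (1985).
\bibitem{O1} OpenAI, The strong hyperk\"ahler SYZ conjecture, preprint, September 2026.
\bibitem{O2} OpenAI, Projective-space bases of Lagrangian fibrations, preprint, September 2026.
\bibitem{Sac} G. Sacc\`a, Compactifying Lagrangian fibrations, preprint (2024).
\bibitem{Sai} M. Saito, Modules de Hodge polarisables, Publ. RIMS 24 (1988).
\bibitem{Sal} S. M. Salamon, Cohomology of K\"ahler manifolds with $c_1=0$, arXiv preprint, February 1995.
\bibitem{Saw1} J. Sawon, On the discriminant locus of a Lagrangian fibration, Math. Ann. 341 (2008).
\bibitem{Saw2} J. Sawon, Topological bounds on hyperk\"ahler manifolds, arXiv:2112.11617.
\bibitem{V} M. Verbitsky, Hyperholomorphic bundles over a hyperk\"ahler manifold, J. Algebraic Geom. 5 (1996).
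\bibitem{Vo} C. Voisin, Chow ring and gonality of general abelian varieties, Ann. H. Lebesgue 1 (2018).
\bibitem{Z} S. Zucker, Hodge theory with degenerating coefficients, Ann. of Math. 109 (1979).
\end{thebibliography}

\end{document}
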